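\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}

\title{Computing the cut locus at the optimal rate via a Lipschitz stability estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how accurately the cut locus of a point in a closed Riemannian $n$-manifold can be computed. From $N$ values of a $C^k$ metric or embedding, $k\ge3$, we construct a set that has the homotopy type of the cut locus and lies within Hausdorff distance $O(N^{-(k-2)/n})$ of it. No deterministic method has a better rate, and on surfaces the construction takes almost linear time. For real analytic data, accuracy $\eps$ costs a power of $\log(1/\eps)$. For $k\ge 4$ we also find the optimal exponent of randomized methods, which is strictly larger. These results rest on a stability theorem: under a $C^3$ bound, the cut locus is a Lipschitz function of the base point and of the metric, or the embedding, in the $C^2$ norm.
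\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$. Fix a base point $b\in M$, and write $d_b$ for the distance to $b$.

\begin{definition}
The \emph{cut time} of a unit vector $\xi\in T_bM$ is the largest $t$ such that the geodesic $s\mapsto\exp_b(s\xi)$ is minimizing on $[0,t]$. The \emph{cut locus} of $b$ is the set of points that these geodesics reach at their cut times.
\end{definition}

\noindent A $C^1$-small change of a surface can add long branches to its cut locus, so the cut loci of inscribed polyhedra need not converge to the true one. The usual remedy is to filter out the unstable part and to let the filtering parameter tend to zero. This leaves a basic question open. How much information, and how much work, does it take to obtain the \emph{whole} cut locus, conjugate points included, with error $\eps$ and with the correct topology? We answer it for information in every dimension, and for work on surfaces, with no genericity assumption.

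\textbf{Related works.} The earlier results fall into three groups.

\emph{Geodesic tracing.} The methods of \cite{loki,dsc} follow geodesics or geodesic circles on a parametrized surface, and that of \cite{thaw} filters the cut locus of a convex polyhedron. They come without a convergence theorem. Dey and Li \cite{deyli} filter the shortest paths of a graph built on a sample of a surface, and prove convergence.

\emph{Convex optimization.} Our starting point is the work of G\'en\'erau, Oudet and Velichkov \cite{gov1,gov2}. They approximate the cut locus by a $\lambda$-cut locus modelled on \cite{cl}, approximate the latter through an elastic-plastic torsion problem, and discretize this problem by finite elements. Each step converges, but a rate is obtained only for the last one, in measure and with the other parameters fixed. A method based on optimal transport is proposed in \cite{facca}. We know of no earlier method with a proven rate for the Hausdorff distance to the cut locus.

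\emph{Stability.} Albano \cite{albano}, Bhowmick, Itoh and Prasad \cite{bip}, and Bhowmick \cite{bho} show that cut loci converge when the metrics converge in $C^2$. They give no modulus of continuity. For a fixed metric and a fixed source, the cut time is a Lipschitz function of the direction, by Itoh and Tanaka \cite{it} and Li and Nirenberg \cite{ln}. Figalli, Gallou\"et and Rifford \cite[Remark B.19]{fgr} ask whether it is Lipschitz on the whole unit tangent bundle; they prove this on surfaces. For the Euclidean medial axis, Lipschitz stability under ambient $C^{1,1}$ diffeomorphisms is proved in \cite{klw}. The exponent $(k-2)/n$ below also governs the estimation of the reach of a submanifold \cite{abl}.

\textbf{Our results.} We realize $M$ as an analytic and semialgebraic submanifold of $\R^m$, which is always possible by Nash's theorem \cite[Chapter 14]{bcr}. The nearest point projection $\Pi$ onto $M$ is then analytic and semialgebraic near $M$. The norm $|\cdot|$ and the Hausdorff distance $d_H$ are those of $\R^m$. The geometry is given by a \emph{datum} $a$, of one of two kinds:
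\begin{itemize}
\item a \emph{metric}, that is, a map from $M$ to the symmetric $m\times m$ matrices, with $g_a$ the restriction of $a(x)$ to $T_xM$;
\item an \emph{immersion} $a:M\to\R^{m'}$, with $g_a$ the induced metric.
\end{itemize}
All statements hold for both kinds. We set
\[
\A_k(\Lambda)=\{a:\ \norm{a}_{C^k}\le\Lambda,\ \ g_a\ge\Lambda^{-1}|\cdot|^2\},
\]
and denote the cut time and the cut locus of $g_a$ by $\tau_a(b,\xi)$ and $\Cut_b(a)$.

\begin{theorem}\label{thm:stab}
There is $C=C(M,m',\Lambda)$ such that, for all $a,\tilde a\in\A_3(\Lambda)$ and all $\xi\in T_bM$, $\tilde\xi\in T_{\tilde b}M$ of unit length for $g_a$ and $g_{\tilde a}$ respectively,
\begin{align*}
|\tau_a(b,\xi)-\tau_{\tilde a}(\tilde b,\tilde\xi)|&\le C\big(\norm{a-\tilde a}_{C^2}+|b-\tilde b|+|\xi-\tilde\xi|\big),\\
d_H\big(\Cut_b(a),\Cut_{\tilde b}(\tilde a)\big)&\le C\big(\norm{a-\tilde a}_{C^2}+|b-\tilde b|\big).
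\end{align*}
\end{theorem}

\noindent The case $a=\tilde a$ answers the question of \cite{fgr}. For immersions, the right-hand sides control the difference of the metrics only in $C^1$.

The cut locus is a strong deformation retract of $M\setminus\{b\}$. We require the same of the computed set, which then has the homotopy type of the cut locus, with no spurious component or loop.

\begin{definition}
An \emph{$\eps$-approximation} of $\Cut_b(a)$ is a compact strong deformation retract $K$ of $M\setminus\{b\}$ such that $d_H(K,\Cut_b(a))\le\eps$.
\end{definition}

We count operations as is usual in computational geometry: an arithmetic operation on real numbers, a comparison, and a root of a polynomial of bounded degree each cost one unit. Algorithms and constants may depend on $M,m',\Lambda,k$ and on the number $\delta$ below.

\begin{theorem}\label{thm:algo}
\textup{(i)} Let $k\ge3$ and $\delta>0$. There is an algorithm with the following property for all small $h$. Given the values of $a\in\A_k(\Lambda)$, with errors at most $\Lambda h^k$, on any $h$-dense set of $N$ points of $M$, it returns a $Ch^{k-2}$-approximation of $\Cut_b(a)$. In particular
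\[
N=O\big(\eps^{-n/(k-2)}\big)
\]
values suffice for an $\eps$-approximation. The number of operations is $O(N^{1+\delta})$ if $n=2$. In every dimension it is polynomial in $N$, with an exponent that depends only on $M$.

\textup{(ii)} Suppose that $a\in\A_3(\Lambda)$ extends holomorphically, with $|a|\le\Lambda$, to the $\Lambda^{-1}$-neighborhood of $M$ in $\mathbb C^m$. Then an $\eps$-approximation containing $\Cut_b(a)$ can be computed from $O(\log^n(1/\eps))$ values of $a$ in $O(\log^C(1/\eps))$ operations.
\end{theorem}

\noindent The output is an explicit semialgebraic set. In (i) with $n=2$, it is given by the list of algebraic arcs that form its boundary, a Jordan curve. Part (i) applies to triangulated surfaces. Indeed, if $S\subset\R^m$ is a normal graph over $M$ and $a=(\Pi|_S)^{-1}$, then a vertex $y\in S$ is the value of $a$ at $\Pi(y)$. So the vertices of a mesh of size $h$ determine the cut locus of $S$ up to $O(h^{k-2})$, even though the cut locus of the mesh may be far from it.

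\begin{theorem}\label{thm:lower}
Let $k\ge3$, and let $\Lambda$ be large enough. For immersions, assume that $m'\ge n+m+2$, or that $M=\Sp^n$ and $m'\ge n+1$. Every deterministic algorithm that evaluates $a$ at $N$ points, chosen adaptively or not, has Hausdorff error at least $cN^{-(k-2)/n}$ for some smooth $a\in\A_k(\Lambda)$.
\end{theorem}

\begin{theorem}\label{thm:random}
Let $k\ge4$, let $N$ be large, and set
\[
\beta=\min\Big\{\frac{k-3/2}{n},\ \frac{k-2}{n-1}\Big\}.
\]
There is a randomized algorithm that evaluates $a\in\A_k(\Lambda)$ at most $N$ times and returns, with probability at least $2/3$, an $N^{-\beta}(\log N)^C$-approximation of $\Cut_b(a)$. Under the assumptions of Theorem \ref{thm:lower}, no randomized algorithm with $N$ evaluations has Hausdorff error at most $N^{-\beta}(\log N)^{-C}$ with probability at least $2/3$ for every $a\in\A_k(\Lambda)$.
\end{theorem}

These are complexity results. We have not implemented the algorithms, and the constants in the proofs are large. For $n\ge3$, optimality is claimed for the number of evaluations only.

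\textbf{Our method.} We first fit a piecewise algebraic datum to the samples. By Theorem \ref{thm:stab}, this moves the cut locus by $O(\eps)$, where $\eps=h^{k-2}$. We then follow the geodesics of the fitted datum, and stop each of them shortly before it meets the wave front delayed by about $\eps^3$. The stopped geodesics fill a ball, and the output is its complement.

Section \ref{sec:stab} contains the stability estimate, and section \ref{sec:front} the analysis of the stopping rule. In section \ref{sec:disc} we discretize and prove Theorem \ref{thm:algo}. Theorem \ref{thm:lower} is proved in section \ref{sec:lower}, and Theorem \ref{thm:random} in section \ref{sec:random}.

\section{Stability of the cut locus}\label{sec:stab}

In this section and the next, all data belong to $\A_3(\Lambda)$, and the positive constants $c,C$ are uniform over this class. The metrics $g_a$ are bounded in $C^2$, and their distances are uniformly comparable with the Euclidean one. We can therefore fix $T$ and $t_0\in(0,1/4)$ such that the diameter is at most $T-1$, the injectivity radius exceeds $2t_0$, the map $\exp_x$ is uniformly bi-Lipschitz on the ball of radius $2t_0$, and $\Hess d_x\le C/d_x$ where $0<d_x\le2t_0$. We use the classical fact that, at its cut time, a geodesic from $b$ either reaches a conjugate point or meets another minimizing geodesic from $b$; see \cite[Chapter III]{sakai}.

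\subsection{The exponential map}

Choose a frame, that is, a linear isometry $e:\R^n\to(T_bM,g_a)$. For $t\in[0,T]$ and $v\in\Sp^{n-1}$, set
\[
X(t,v)=E(tv)=\exp_b(t\,ev),\qquad \tau(v)=\tau_a(b,ev).
\]
A dot denotes the derivative in $t$. The momentum $P(t,v)\in T_XM\subset\R^m$ is defined by $P\cdot z=g_a(\dot X,z)$ for $z\in T_XM$. The Gauss lemma reads
\begin{equation}\label{eq:gauss}
P\cdot D_vX=0 .
\end{equation}

Let $F$ be the parallel transport of $e$ along $X(\cdot,v)$, and $R$ the matrix of the Jacobi operator in the frame $F$. Let $J$ solve $\ddot J+RJ=0$ with $J(0)=0$ and $\dot J(0)=I$. Then $D_vX=FJ$ on $v^\perp$. The Christoffel symbols and the curvature at $x$ are smooth functions of $x$ and of the $2$-jet $j^2a(x)$; for immersions this follows from the Gauss equation. Hence $Z=(X,\dot X,F,J,\dot J)$ stays bounded and solves an equation
\begin{equation}\label{eq:ode}
\dot Z=V\big(Z,j^2a(X)\big),
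\end{equation}
where $V$ is smooth and does not depend on $a$. After extending $V$ and cutting it off, we may assume that it has compact support in a Euclidean space.

Since $a$ is bounded in $C^3$, the right-hand side of \eqref{eq:ode} is uniformly Lipschitz in $Z$. Therefore $X$, $\dot X$, $P$ and $D_vX$ are uniformly Lipschitz in $(t,v)$. Running the geodesic flow backwards, we also get
\begin{equation}\label{eq:back}
|v-w|\le C\big(|X(t,v)-X(s,w)|+|P(t,v)-P(s,w)|+|t-s|\big).
\end{equation}

Let $L(t,v)$ be the derivative of $V$ in its second variable at $(Z,j^2a(X))$. It is uniformly bounded and Lipschitz. We define the seminorm
\begin{equation}\label{eq:semi}
[f]_a=\sup_{t\le T,\ v\in\Sp^{n-1}}\Big|\int_0^tL(s,v)\,j^2f(X(s,v))\,ds\Big|\le C\norm f_{C^2}.
\end{equation}
Consider a second triple $(\tilde a,\tilde b,\tilde e)$, whose objects carry a tilde, and set
\[
\Delta=\norm{X-\tilde X}_{C^1([0,T]\times\Sp^{n-1})}+\norm{g_a-g_{\tilde a}}_{C^0},\qquad f=a-\tilde a .
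\]
Taylor's formula gives
\[
\dot Z-\dot{\tilde Z}=L\,j^2f(X)+O(\norm f_{C^2}^2)+O(|Z-\tilde Z|).
\]
We integrate in time and apply Gronwall's lemma to obtain
\begin{equation}\label{eq:gronwall}
\Delta\le C\big(|b-\tilde b|+|e-\tilde e|+[f]_a+\norm f_{C^1}+\norm f_{C^2}^2\big).
\end{equation}

\subsection{The cut time}

\begin{proposition}\label{prop:stab}
We have $|\tau(v)-\tilde\tau(v)|\le C\Delta$ for every $v\in\Sp^{n-1}$. Consequently $d_H(\Cut_b(a),\Cut_{\tilde b}(\tilde a))\le C\Delta$.
\end{proposition}

The proof uses the following lemma. It is obtained by touching $d_b$ from both sides, a device familiar from Mather's graph theorem and weak KAM theory \cite{mather,fathi}. It matters that the second geodesic is not assumed to be minimizing.

\begin{lemma}\label{lem:two}
Let $s,t\in[t_0,T]$, $v,w\in\Sp^{n-1}$ and $r>0$, with $t+r\le\tau(v)$. Set $x=X(t,v)$, $p=P(t,v)$ and $y=X(s,w)$. Then
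\begin{equation}\label{eq:two}
c\,r\,|v-w|^2\le s-t-p\cdot(y-x)+\frac Cr\big(|y-x|^2+|s-t|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $q=P(s,w)$. We claim that, for all $z\in M$,
\begin{align}
d_b(z)&\le s+q\cdot(z-y)+C|z-y|^2,\label{eq:upper}\\
d_b(z)&\ge t+p\cdot(z-x)-Cr^{-1}|z-x|^2.\label{eq:lowersupp}
\end{align}
For the first inequality, note that $d_b\le s-t_0+d_{X(s-t_0,w)}$. The right-hand side has value $s$ and differential $q$ at $y$, and its Hessian is at most $C$ on the geodesic ball $B(y,t_0/2)$. Since geodesics have bounded acceleration in $\R^m$, this gives \eqref{eq:upper} on that ball. Outside the ball it suffices to enlarge $C$.

For the second, let $r_1=\min(r,t_0)\ge cr$. Since $t+r_1\le\tau(v)$, we have $d_b\ge t+r_1-d_{X(t+r_1,v)}$. The right-hand side has value $t$ and differential $p$ at $x$, and its Hessian is at least $-C/r$ on $B(x,r_1/2)$. Outside this ball $|z-x|\ge cr$, and \eqref{eq:lowersupp} follows from $d_b(z)\ge t-C|z-x|$.

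Subtracting the two inequalities, we get
\[
(p-q)\cdot(z-y)\le s-t-p\cdot(y-x)+Cr^{-1}\big(|z-y|^2+|y-x|^2\big).
\]
Let $\zeta$ be the orthogonal projection of $p-q$ on $T_yM$. For a small constant $\kappa>0$, take
\[
z=\Pi(y+\kappa r\zeta)=y+\kappa r\zeta+O(\kappa^2r^2|\zeta|^2).
\]
The terms in $\kappa^2$ can be absorbed, and we are left with
\[
\tfrac12\kappa r|\zeta|^2\le s-t-p\cdot(y-x)+Cr^{-1}|y-x|^2 .
\]
Finally $|p-q|\le|\zeta|+C|y-x|$, because $p\in T_xM$ and $q\in T_yM$. Together with \eqref{eq:back} and $r\le T$, this proves \eqref{eq:two}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
We may assume that $\Delta>0$ and, by symmetry, that $t:=\tilde\tau(v)<\tau(v)$. Set $r=\tau(v)-t$. For a unit speed arc of great circle $u:[0,\theta]\to\Sp^{n-1}$ with $u(0)=v$ and $0<\theta\le\pi$, write $x(\sigma)=X(t,u(\sigma))$ and $p(\sigma)=P(t,u(\sigma))$, and define $\tilde x,\tilde p$ in the same way. We will find an arc such that
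\begin{equation}\label{eq:goal}
|x(\theta)-x(0)|\le C\Delta\theta,\qquad |p(0)\cdot(x(\theta)-x(0))|\le C\Delta\theta^2 .
\end{equation}
Lemma \ref{lem:two} with $s=t$ and $w=u(\theta)$ then gives $cr\le C\Delta+C\Delta^2/r$, whence $r\le C\Delta$. By \eqref{eq:gauss}, on any arc we have
\begin{equation}\label{eq:parts}
p(0)\cdot(x(\theta)-x(0))=\int_0^\theta(p(0)-p)\cdot x'\,d\sigma ,
\end{equation}
and the same identity holds for $\tilde x,\tilde p$. Recall also that $|p(0)-p|\le C\theta$.

\emph{case 1: $\tilde X(t,v)$ is a conjugate point.} There is a unit vector $u_0\perp v$ in the kernel of $D_v\tilde X(t,v)$. Take $u'(0)=u_0$, so that $|x'(0)|\le\Delta$. For small $\theta$ we have $|x'|\le2\Delta$ on the whole arc, and \eqref{eq:goal} follows from \eqref{eq:parts}.

\emph{case 2: $\tilde X(t,w)=\tilde X(t,v)$ for some $w\ne v$.} Take an arc from $v$ to $w$. The curve $\tilde x$ is closed and $|x'-\tilde x'|\le\Delta$, which gives the first inequality in \eqref{eq:goal}. Moreover $\tilde x'$ is uniformly Lipschitz and has mean zero, so $|\tilde x'|\le C\theta$. The left-hand side of \eqref{eq:parts} vanishes for $\tilde x,\tilde p$. Subtracting the two identities, we find
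\begin{align*}
p(0)\cdot(x(\theta)-x(0))={}&\int_0^\theta(p(0)-p)\cdot(x'-\tilde x')\,d\sigma\\
&+\int_0^\theta\big((p-\tilde p)(0)-(p-\tilde p)\big)\cdot\tilde x'\,d\sigma .
\end{align*}
Since $|p-\tilde p|\le C\Delta$, both integrands are $O(\Delta\theta)$. This proves \eqref{eq:goal}.

The estimate on the cut loci follows by comparing $X(\tau(v),v)$ with $\tilde X(\tilde\tau(v),v)$ for each $v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
In each inequality we may assume that the right-hand side is small. Choose $e$ with first vector $\xi$. Projecting its vectors on $T_{\tilde b}M$ and applying the Gram--Schmidt process for $g_{\tilde a}$, we get a frame $\tilde e$ with
\[
|e-\tilde e|\le C\big(|b-\tilde b|+\norm{a-\tilde a}_{C^1}\big).
\]
We can also impose that its first vector is $\tilde\xi$, at the price of adding $C|\xi-\tilde\xi|$. Both inequalities now follow from Proposition \ref{prop:stab}, \eqref{eq:semi} and \eqref{eq:gronwall}.
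\end{proof}

For $\tilde b=b$, the same proof gives a sharper bound, which we use in section \ref{sec:random}:
\begin{equation}\label{eq:weak}
d_H\big(\Cut_b(a),\Cut_b(\tilde a)\big)\le C\big([a-\tilde a]_a+\norm{a-\tilde a}_{C^1}+\norm{a-\tilde a}_{C^2}^2\big).
\end{equation}

\section{Approximation with a delayed wave front}\label{sec:front}

We now recover the cut locus from an approximation of the exponential map, which need not be the exponential map of any metric. Let $B_T$ be the closed ball of radius $T$ in $\R^n$. Let $\eps>0$ be small, set $\eta=\eps^3$, and suppose that $G:B_T\to M$ satisfies
\begin{equation}\label{eq:G}
\norm{G-E}_{C^1(B_T)}\le\eta .
\end{equation}
Fix a constant $\lambda$ such that $d_x(y)\le\frac\lambda5|x-y|$ for all $x,y\in M$ and all data in the class. For $t\in[t_0,T]$ and $v,w\in\Sp^{n-1}$, define
\begin{equation}\label{eq:rho}
\begin{aligned}
\Psi(t,v,w)&=t+\frac T\eta\Big(\big|G(tv)-G((t-\lambda\eta)w)\big|-2\eta\Big)_+,\\
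\rho(v)&=\min_{t,w}\Psi(t,v,w).
\end{aligned}
\end{equation}
Roughly, $\rho(v)$ is the first time at which the ray $v$ comes within $2\eta$ of the front delayed by $\lambda\eta$. The penalized form makes $\rho$ continuous. For a constant $A$, set
\begin{equation}\label{eq:K}
D=\{tv:\ v\in\Sp^{n-1},\ 0\le t<\rho(v)-2A\eps\},\qquad K=M\setminus G(D).
\end{equation}

\begin{proposition}\label{prop:front}
There is a constant $A$ such that, for all $\eps\le c$, we have $\tau\le\rho\le\tau+A\eps$, the map $G$ is injective on $\overline D$, and $K$ is a $C\eps$-approximation of $\Cut_b(a)$ that contains $\Cut_b(a)$.
\end{proposition}

We first quantify the behavior of a geodesic just before and just after its cut time. For $r\ge0$, let $\Omega_r=\{tv:\ v\in\Sp^{n-1},\ 0\le t\le\tau(v)-r\}$. Thus $E(\Omega_0)=M$ and $E(\partial\Omega_0)=\Cut_b(a)$.

\begin{lemma}\label{lem:gap}
\textup{(a)} If $z\in\Omega_r$ and $z'\in\Omega_0$, then $|E(z)-E(z')|\ge c\,r\,|z-z'|$.

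\textup{(b)} If $t=\tau(v)+\sigma$ with $0\le\sigma\le t_0$, then $t-d_b(X(t,v))\ge c\,\sigma^3$.
\end{lemma}

\begin{proof}
(a) Assume $r>0$, and write $z=tv$, $z'=sw$, $x=E(z)$ and $y=E(z')$. Since $t=d_b(x)$ and $s=d_b(y)$, we have $|s-t|\le C|y-x|$. Suppose that $s,t\ge t_0$. Inequality \eqref{eq:upper}, written at $x$ and evaluated at $y$, gives $s-t-p\cdot(y-x)\le C|y-x|^2$. Then Lemma \ref{lem:two} gives $r|v-w|\le C|y-x|$, and the claim follows. If $s,t\le2t_0$, we use that $E$ is bi-Lipschitz on $B_{2t_0}$. In the remaining case $|s-t|\ge t_0$, so $|y-x|\ge c$.

(b) The function $\phi(\sigma)=t-d_b(X(t,v))$ is Lipschitz and nondecreasing, with $\phi(0)=0$ and $\phi\le2\sigma\le1$. Let $\sigma$ be a point of differentiability. Choose a minimizing geodesic $X(\cdot,w)$ that reaches $X(t,v)$, at time $s=t-\phi(\sigma)\ge t_0$, and let $\alpha$ be the angle between the two geodesics there. By \eqref{eq:upper}, $\phi'(\sigma)=1-\cos\alpha\ge c\alpha^2$. Since $s\le\tau(w)$ and $\tau$ is Lipschitz by Theorem \ref{thm:stab}, we deduce from \eqref{eq:back} that
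\[
\sigma-\phi(\sigma)\le\tau(w)-\tau(v)\le C|v-w|\le C(\alpha+\phi(\sigma)).
\]
Hence $\sigma^2\le C(\phi'+\phi)$ almost everywhere. Integrating and using the monotonicity of $\phi$, we get $\sigma^3\le C\phi(\sigma)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:front}]
\emph{step 1.} If $t\le\tau(v)$, the points $E(tv)$ and $E((t-\lambda\eta)w)$ are at Riemannian distance at least $\lambda\eta$, hence at Euclidean distance at least $5\eta$. The corresponding values of $G$ are at least $3\eta$ apart, so $\Psi\ge T$. As $\Psi\ge t$ in all cases, we get $\rho\ge\tau$.

Let $A=(\lambda/c)^{1/3}$, with $c$ from Lemma \ref{lem:gap}(b). By that lemma and continuity, some $t\in[\tau(v),\tau(v)+A\eps]$ satisfies $d_b(E(tv))=t-\lambda\eta$. Then $E(tv)=E((t-\lambda\eta)w)$ for some $w$, and $\Psi(t,v,w)=t$. Hence $\rho\le\tau+A\eps$.

\emph{step 2.} By step 1, $\overline D\subset\Omega_{A\eps}$. Lemma \ref{lem:gap}(a) and \eqref{eq:G} give
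\[
|G(z)-G(z')|\ge(c\eps-\eps^3)|z-z'|\qquad\text{for }z,z'\in\overline D,
\]
so $G$ is injective on $\overline D$. By invariance of domain, $G(D)$ is open in $M$, and its boundary is $G(\partial D)$.

\emph{step 3.} The function $tv\mapsto\tau(v)-t$ is uniformly Lipschitz outside $B_{t_0/2}$. It vanishes on $\partial\Omega_0$ and lies between $A\eps$ and $2A\eps$ on $\partial D$, and these two sets lie outside $B_{t_0}$. Therefore
\[
\dist(\overline D,\partial\Omega_0)\ge c\eps,\qquad \dist(\partial D,\Omega_{3A\eps})\ge c\eps .
\]
If $(z,z')$ belongs to $\overline D\times\partial\Omega_0$ or to $\partial D\times\Omega_{3A\eps}$, Lemma \ref{lem:gap}(a) thus gives
\[
|G(z)-E(z')|\ge c\eps^2-\eps^3>0 .
\]
The first case shows that $\Cut_b(a)\subset K$. The second shows that the connected set $E(\Omega_{3A\eps})$ avoids the boundary of $G(D)$. This set contains the ball $B(b,t_0)$, hence the point $G(0)$, so it is contained in $G(D)$. It follows that $b\in G(D)$, and that every point of $K$ has the form $X(t,v)$ with $0\le\tau(v)-t<3A\eps$. Hence $d_H(K,\Cut_b(a))\le C\eps$.

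\emph{step 4.} Since $\rho$ is continuous, $G(\overline D)$ is a closed topological ball with $b$ in its interior. We retract $G(\overline D)\setminus\{b\}$ onto $G(\partial D)$ and keep $K$ fixed. This is a strong deformation retraction of $M\setminus\{b\}$ onto $K$.
\end{proof}

\section{Discretization}\label{sec:disc}

A semialgebraic set or function has \emph{bounded complexity} if it is defined by $O(1)$ polynomials of degree $O(1)$. We use two published facts. First, for a fixed number of variables, the quantifiers in a formula over the reals can be eliminated in a number of operations polynomial in its length and in the degrees, with an exponent that depends only on the number of variables \cite{bpr}. In particular, a construction of bounded complexity costs $O(1)$. Second, the lower envelope of $s$ partially defined functions of one variable, each of bounded complexity, can be computed in $O(s^{1+\delta})$ operations for every $\delta>0$ \cite[Chapter 6]{sa}.

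\subsection{Local polynomial reconstruction}

The next lemma is standard in scattered data approximation; see \cite{wendland}.

\begin{lemma}\label{lem:rec}
Fix integers $1\le k\le k'$. Let $\norm u_{C^k(M)}\le H$, and suppose that $u$ is known with errors $O(Hh^k)$ on an $h$-dense set of $N$ points, with $h$ small. In $O(N\log N)$ operations one can compute a function $u_h\in C^{k'}(M)$ such that
\[
\norm{u-u_h}_{C^j}\le CHh^{k-j}\ \ (j\le k),\qquad \norm{u_h}_{C^j}\le CHh^{k-j}\ \ (k\le j\le k').
\]
On each ball of radius $h$, the function $u_h$ has bounded complexity and depends on $O(1)$ samples. The same holds on $B_T$ for a function given on $B_{T+1}$, and $u_h$ is then piecewise polynomial on a grid of cubes.
\end{lemma}

\begin{proof}
Fix a finite atlas of analytic semialgebraic charts and a subordinate semialgebraic partition of unity of class $C^{k'}$. Multiplying it by tensor product B-splines of mesh $h$, we get a partition of unity $(\chi_i)$ of bounded complexity with $\norm{\chi_i}_{C^j}\le Ch^{-j}$. The supports have diameter $O(h)$, and each ball of radius $h$ meets $O(1)$ of them.

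Fix a unisolvent configuration for the polynomials of degree less than $k$. In the chart of $\chi_i$, place a copy of it dilated by $C_0h$ at the support of $\chi_i$, and move each of its points by $O(h)$ to a sample point. These sample points are found by sorting. If $C_0$ is a large constant, the new configuration is uniformly unisolvent after rescaling. Let $Q_i$ interpolate the given values on it. Comparison with a Taylor polynomial of $u$ gives $|D^j(u-Q_i)|\le CHh^{k-j}$ for $j\le k$ on the support of $\chi_i$. In particular, all derivatives of $Q_i$ are $O(H)$.

Set $u_h=\sum\chi_iQ_i$. The two estimates follow from the Leibniz rule, applied to $u_h-u=\sum\chi_l(Q_l-u)$ and, on the support of $\chi_i$, to $u_h-Q_i=\sum_l\chi_l(Q_l-Q_i)$. On a ball no atlas is needed.
\end{proof}

\subsection{Data of class $C^k$}

\begin{proof}[Proof of Theorem \ref{thm:algo}\textup{(i)}]
Let $\vartheta\in(0,1)$ be small in terms of $\delta$, and fix an integer $\nu\ge k$ with $\vartheta(\nu-1)>3(k-2)$. Set
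\[
\eps=h^{k-2},\qquad \eta=\eps^3,\qquad \ell=h^{1+\vartheta}\ge\eta .
\]

\emph{step 1: the datum.} Lemma \ref{lem:rec} with $k'=\nu+2$ gives $a_h\in\A_3(C\Lambda)$ with $\norm{a-a_h}_{C^2}\le C\eps$. By Theorem \ref{thm:stab},
\begin{equation}\label{eq:fit}
d_H(\Cut_b(a),\Cut_b(a_h))\le C\eps .
\end{equation}
From now on $X$, $E$ and $\tau$ are those of $a_h$, and sections \ref{sec:stab} and \ref{sec:front} are used in the class $\A_3(C\Lambda)$.

\emph{step 2: the exponential map.} Let $W$ be the geodesic vector field of $a_h$, extended near $TM\subset\R^{2m}$ by projection. It depends smoothly on $j^2a_h$. Since $k\ge3$, Lemma \ref{lem:rec} and the chain rule give $|D^jW|\le Ch^{1-j}$ for $1\le j\le\nu$ and bounded velocities. The $j$-th derivative of the flow solves a linear equation with bounded coefficient $DW$, whose source is $O(h^{1-j})$ by induction. Hence $\norm E_{C^\nu(B_{T+1})}\le Ch^{1-\nu}$. Likewise, the time derivative of order $\nu+1$ of a trajectory is $O(h^{1-\nu})$.

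We take an $\ell$-dense set of $O(\ell^{1-n})$ directions and integrate each geodesic up to time $T+1$ by the Taylor method of order $\nu$ with step $\ell$. A step costs $O(1)$ and has error $O(h^{1-\nu}\ell^{\nu+1})$, and the exact flow is uniformly Lipschitz. We thus obtain $E$ with errors $O(h^{1-\nu}\ell^\nu)$ on a $C\ell$-dense subset of $B_{T+1}$ with $O(\ell^{-n})$ points. Apply Lemma \ref{lem:rec} at order $\nu$ to these values, and compose the result with $\Pi$. We get $G:B_T\to M$ with
\[
\norm{G-E}_{C^1}\le C(\ell/h)^{\nu-1}\le\eta .
\]
By Proposition \ref{prop:front} and \eqref{eq:fit}, the set $K$ in \eqref{eq:K} is a $C\eps$-approximation of $\Cut_b(a)$.

\emph{step 3: the cost in any dimension.} Since $N\ge ch^{-n}$, computing $G$ takes $O(N^{1+\vartheta}\log N)$ operations. The map $G$ is the composition of $\Pi$ with a map made of $O(N^2)$ polynomial pieces of bounded degree. So \eqref{eq:rho} and \eqref{eq:K} define $K$ by a formula of length $O(N^2)$ in which the number of variables depends only on $m$. Quantifier elimination gives the polynomial bound.

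\emph{step 4: the cost on surfaces.} Let $n=2$. Divide $[t_0,T]$ into intervals $I$ and $\Sp^1$ into arcs $U$ of length comparable to $\ell$, with marked points $t_I$ and $v_U$. Call $(I,U,U')$ \emph{active} if
\[
|G(t_Iv_U)-G(t_Iv_{U'})|\le C_1\ell .
\]
As $G$ is uniformly Lipschitz and $\eta\le\ell$, we can fix $C_1$ so that $\Psi>T\ge\rho$ on $I\times U\times U'$ for every inactive triple. Therefore $\rho$ is the lower envelope of the functions
\[
U\ni v\longmapsto\min_{t\in I,\,w\in U'}\Psi(t,v,w)
\]
over the active triples, and each of these functions has bounded complexity.

To count them, fix $v\neq w$, and set $\theta=|v-w|$ and $z(t)=X(t,v)-X(t,w)$. The geodesic flow is uniformly bi-Lipschitz on $[0,T]$, so $|z|+|\dot z|\ge c\theta$ and $|\ddot z|\le C\theta$. We claim that, for each fixed $C_2$,
\[
\big|\{t\in[0,T]:|z(t)|\le C_2\ell\}\big|\le C\ell/\theta .
\]
This is trivial if $C_2\ell\ge c\theta/2$. Otherwise, divide $[0,T]$ into $O(1)$ short intervals. If one of them contains a time $t_1$ with $|z(t_1)|\le C_2\ell$, then $|\dot z(t_1)|\ge c\theta/2$. The component of $z$ along $\dot z(t_1)$ then grows at rate at least $c\theta/4$ on that interval, which proves the claim.

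So each pair $U\ne U'$ belongs to $O(1/|v_U-v_{U'}|)$ active triples, and each pair $U=U'$ to $O(1/\ell)$. In total there are $O(\ell^{-2}\log(1/\ell))$ active triples. We list them by sorting the points $G(t_Iv_U)$, for each $I$, into a grid of mesh $C_1\ell$ and testing neighboring cells. The number of tests obeys the same bound.

The envelope $\rho$ is therefore computed in $N^{1+O(\vartheta)}$ operations. It remains to write $\partial K=G(\partial D)$ as a list of arcs. Since $\tau$ is Lipschitz and $|\rho-\tau|\le A\eps\le Ah$, the part of $\partial D$ over an arc $U$ meets $O(h^{-\vartheta})$ cells of the grid defining $G$. This last subdivision keeps the total at $N^{1+O(\vartheta)}$, which is $O(N^{1+\delta})$.
\end{proof}

\subsection{Analytic data}

\begin{proof}[Proof of Theorem \ref{thm:algo}\textup{(ii)}]
Consider a bounded holomorphic function on a polydisc, and a concentric real cube that is small enough relative to the polydisc. By Hermite's remainder formula, tensor product interpolation of degree $d$ at equispaced nodes of the cube has error $O(e^{-cd})$ on a fixed complex neighborhood of the cube. Errors in the nodal values are amplified by at most $C^d$.

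Cover $M$ by a fixed finite family of such cubes in charts. From $O(d^n)$ values of $a$ we obtain polynomial approximations of the coefficients of $g_a$. They give the geodesic equation with error $O(e^{-cd})$ on fixed complex neighborhoods. They also give, with the same error, the frame $e$ obtained by the Gram--Schmidt process from a fixed basis of $T_bM$.

The solutions of the exact and approximate equations are holomorphic in time on discs of a fixed radius. So a bounded number of Taylor steps of degree $d$ gives $E(z)$, for any $z\in B_{T+1}$, with error $O(e^{-cd})$. Each step takes $d^{O(1)}$ operations on truncated power series.

By holomorphic dependence on initial conditions, $E$ is holomorphic and bounded on a fixed complex neighborhood of $B_{T+1}$. Cover $B_T$ by a fixed finite family of small cubes. On each of them, interpolate the computed values of $E$ with degree $d'=\lceil C\log(1/\eps)\rceil$, and take $d$ to be a large constant multiple of $d'$. Glue the interpolants with a fixed piecewise polynomial $C^1$ partition of unity, and compose with $\Pi$. The resulting map $G$ satisfies \eqref{eq:G} for the datum $a$ itself. By Proposition \ref{prop:front}, $K$ is a $C\eps$-approximation containing $\Cut_b(a)$. It is defined by $O(1)$ polynomials of degree $O(d')$ in $O(1)$ variables, so quantifier elimination costs $d^{O(1)}$. We conclude by replacing $\eps$ with $\eps/C$.
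\end{proof}

\section{Optimality of the rate}\label{sec:lower}

We construct perturbations that avoid the evaluation points and bring a conjugate point forward.

\subsection{A family of perturbations}

On $\Sp^n\subset\R^{n+1}$, consider the meridians $\gamma_v(t)=(v\sin t,\cos t)$ and the cap $\mathcal H=\{y_1>-1/2\}$. Identify a disc of $M$ with the larger cap $\{y_1>-3/4\}$, in such a way that $b$ is the north pole. Choose a smooth map $\varphi:M\to\Sp^n$ equal to the identity on $\{y_1\geq-2/3\}$. Choose also a smooth function $\omega$ that vanishes on $\mathcal H$ and equals $1$ outside $\{y_1>-2/3\}$. Then
\[
x\longmapsto\big(\varphi(x),\,\omega(x),\,\omega(x)x\big)
\]
embeds $M$ in $\R^{n+m+2}$. Let $a_*$ be this embedding, or the metric that it induces. If $M=\Sp^n$, we use the standard embedding instead, with $\varphi$ the identity.

The metric $g_{a_*}$ is round on $\mathcal H$, and $\varphi$ is $1$-Lipschitz. So the meridians with $v_1>0$ minimize up to time $\pi$, and the hemisphere $\{y_1>0\}$ contains no cut point. In particular
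\begin{equation}\label{eq:far}
\dist(\gamma_v(t),\Cut_b(a_*))\ge c\sin t\qquad\text{for }v_1\ge1/2,\ 0\le t\le\pi .
\end{equation}

For small $h$, choose a maximal $Ch$-separated set $\mathcal V$ of directions with $v_1\ge1/2$, and a maximal $Ch$-separated set of times $s_j\in[\pi/3,2\pi/3]$, with $C$ large. Their cardinalities are comparable to $h^{1-n}$ and $h^{-1}$. Let $\chi:\R\to[0,1]$ be smooth, supported in $[-1,1]$ and equal to $1$ near $0$. In Fermi coordinates $(t,z)\in\R\times\R^{n-1}$ along $\gamma_v$, set
\[
\psi_{vj}(t,z)=-\tfrac12h^{k-2}|z|^2\,\chi\Big(\frac{t-s_j}h\Big)\chi\Big(\frac{|z|}h\Big).
\]
We call the supports of these functions \emph{cells}, and the cells with a given $v$ a \emph{row}. The cells are disjoint, and $\gamma_v([0,\pi])$ meets only those of its own row. For coefficients $\sigma_{vj}\in\{-1,0,1\}$, let $\psi=\sum\sigma_{vj}\psi_{vj}$, and define
\[
a_\sigma=(1+2\psi)a_*\ \text{ for metrics},\qquad a_\sigma=(1+\psi)a_*\ \text{ for immersions}.
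\]
Then $\norm{a_\sigma-a_*}_{C^l}\le Ch^{k-l}$ for $l\le k$, so all the $a_\sigma$ belong to $\A_k(\Lambda)$ if $\Lambda$ is large.

\begin{lemma}\label{lem:move}
There are weights $w_j\in[ch^{k-1},Ch^{k-1}]$ such that, for all $\sigma$ and all $v\in\mathcal V$,
\[
d_H(\Cut_b(a_\sigma),\Cut_b(a_*))\ge c\,I_v,\qquad\text{where }I_v=\sum_j\sigma_{vj}w_j .
\]
\end{lemma}

\begin{proof}
Both $\psi$ and $d\psi$ vanish along $\gamma_v$, so $\gamma_v$ is a unit speed geodesic of $a_\sigma$. Along it, $\Hess\psi=-q(t)|dz|^2$, with
\[
q(t)=h^{k-2}\sum_j\sigma_{vj}\,\chi\Big(\frac{t-s_j}h\Big).
\]
Every plane containing $\dot\gamma_v(t)$ therefore has sectional curvature $1+q(t)$. For metrics, this is the formula for a conformal change. For immersions, it is the Gauss equation, since the second fundamental form is $dt^2+(1+q)|dz|^2$.

Set $w_j=h^{k-2}\int\chi((t-s_j)/h)\sin^2t\,dt$, so that $I_v=\int q\sin^2t\,dt\le\pi$. We may assume that $I_v>0$. For $3\pi/4\le t_1<\pi$, take a parallel unit normal field multiplied by $\sin(\pi t/t_1)$. Its index form on $[0,t_1]$ equals
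\[
\frac{\pi^2-t_1^2}{2t_1}-\int q(t)\sin^2\Big(\frac{\pi t}{t_1}\Big)\,dt\le C(\pi-t_1)-I_v .
\]
This is negative for $t_1=\pi-cI_v$ with $c$ small, so the cut time of $\gamma_v$ for $a_\sigma$ is at most $\pi-cI_v$. It is at least $\pi/6$, because the ball of radius $\pi/6$ about $b$ is still round. We conclude with \eqref{eq:far}.
\end{proof}

\subsection{Deterministic algorithms}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Take $h=cN^{-1/n}$, so that there are at least $2N$ cells, and run the algorithm on $a_*$. In some row $v$, at least half of the cells contain no evaluation point. Let $\sigma$ be $1$ on these cells and $0$ elsewhere. The algorithm receives the same values from $a_\sigma$ as from $a_*$, and so it returns the same set. By Lemma \ref{lem:move}, the two cut loci are at Hausdorff distance at least $ch^{k-2}$. For one of the two data, the error is at least half of this.
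\end{proof}

\begin{remark}
The same pair of data shows that three other features of our results cannot be improved.

(a) By Theorem \ref{thm:stab} and interpolation, on $\A_k(\Lambda)$ we have
\[
d_H(\Cut_b(a),\Cut_b(\tilde a))\le C\norm{a-\tilde a}_{C^0}^{1-2/k}.
\]
This exponent is sharp, as is the exponent $1$ in Theorem \ref{thm:stab}, because $\norm{a_\sigma-a_*}_{C^l}\le Ch^{k-l}$.

(b) The construction also works for $k=2$. Under a $C^2$ bound alone, no deterministic algorithm converges uniformly, even on smooth data.

(c) Finitely many values of a smooth datum do not determine the homeomorphism type of the cut locus. For $M=\Sp^n$, the set $\Cut_b(a_*)$ is a point. The set $\Cut_b(a_\sigma)$ contains a point of $\gamma_v((0,\pi))$, and another one on an unperturbed great circle in $\{y_1=0\}$.
\end{remark}

\section{Random sampling}\label{sec:random}

According to \eqref{eq:weak}, the second derivatives of an error matter, to first order, only through their integrals along geodesics. Independent random errors partly cancel in these integrals. We exploit this with the multilevel Monte Carlo idea of Heinrich and Sindambiwe \cite{hs}. The number $\beta$ is the exponent they found for a linear problem: integrating a $C^{k-2}$ function in one variable, with $n-1$ parameters.

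We use two observations. A geodesic of length $T$ splits into $O(1)$ minimizing arcs, so it spends time $O(r)$ in a ball of radius $r$. Also, if $\norm f_{C^3}\le C$, the integral in \eqref{eq:semi} is uniformly Lipschitz in $(t,v)$. Up to an error $O(h^k)$, the supremum in \eqref{eq:semi} can then be taken over a net of $O(h^{-kn})$ points.

\begin{proof}[Proof of Theorem \ref{thm:random}]
\emph{step 1: the algorithm.} For small $h$, let $r_j=2^{-j}h$ for $0\le j\le j_*$, where $j_*\asymp\log(1/h)$ is chosen so that $r_*:=r_{j_*}$ is comparable to $h^{n/(n-1)}$. Set
\[
p_j=(r_j/h)^n\ge c\,r_j,\qquad \eps=h^{k-3/2}+r_*^{k-2}\asymp h^{n\beta}.
\]
Let $a_j$ be the reconstruction of $a$ given by Lemma \ref{lem:rec} on a fixed $r_j$-dense set of $O(r_j^{-n})$ points, and let $(\chi_{ji})_i$ be the partition of unity used there. For $j\geq1$, the function $f_{ji}=\chi_{ji}(a_j-a_{j-1})$ is supported in a ball of radius $Cr_j$ and satisfies $\norm{f_{ji}}_{C^l}\le Cr_j^{k-l}$ for $l\le k$. It depends on $O(1)$ values of $a$.

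Draw independent Bernoulli variables $Y_{ji}$ of mean $p_j$, and set
\[
\hat a=a_0+\sum_{j=1}^{j_*}\sum_i\frac{Y_{ji}}{p_j}f_{ji}.
\]
Only $a_0$ and the terms with $Y_{ji}=1$ need to be computed. By Markov's inequality, this takes at most $Cj_*h^{-n}$ evaluations with probability at least $9/10$. We stop if this number is exceeded.

\emph{step 2: the error.} Since the supports at each level have bounded overlap,
\[
\norm{\hat a-a}_{C^l}\le Ch^n\sum_{j=0}^{j_*}r_j^{k-l-n}\qquad(l\le3).
\]
For $l=3$, as $k\ge4$, this is at most $Ch^n\sum r_j^{1-n}\le C$. For $l\le2$, the terms form a geometric sequence, so it is at most $Cj_*(h^{k-l}+r_*^{k-l-1})$. Using $k\ge4$ again, we obtain
\begin{equation}\label{eq:rem}
\hat a\in\A_3(C),\qquad \norm{\hat a-a}_{C^1}+\norm{\hat a-a}_{C^2}^2\le Cj_*^2\eps .
\end{equation}

Next, write
\[
\hat a-a=(a_{j_*}-a)+\sum_{j,i}\Big(\frac{Y_{ji}}{p_j}-1\Big)f_{ji}.
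\]
The first term has $C^2$ norm $O(\eps)$. Fix $(t,v)$. The contribution of level $j$ to the integral in \eqref{eq:semi} is a sum of $O(1/r_j)$ independent centered variables. Its variance is $O(S_j^2)$, where $S_j^2=r_j^{2k-3}/p_j$. Each variable is bounded by $Cr_j^{k-1}/p_j$, which is at most $CS_j$ because $p_j\ge cr_j$. The sequence $S_j$ is geometric, with $S_0=h^{k-3/2}$ and $S_{j_*}\le Cr_*^{k-2}$, so $S_j\le C\eps$.

By Bernstein's inequality, this contribution exceeds $u\eps$ with probability at most $Ce^{-cu}$ for $u\ge1$. We take $u=Cj_*$ with $C$ large, and use a union bound over the levels and the net. With probability $1-o(1)$ we get $[\hat a-a]_a\le Cj_*^2\eps$. Then \eqref{eq:weak} and \eqref{eq:rem} give
\[
d_H(\Cut_b(a),\Cut_b(\hat a))\le Cj_*^2\eps .
\]
The datum $\hat a$ is known everywhere, so Theorem \ref{thm:algo}(i) provides an $\eps$-approximation of $\Cut_b(\hat a)$ without further evaluations of $a$. Choosing $h^n=C\log N/N$ proves the upper bound.

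\emph{step 3: a first lower bound.} We return to the family of section \ref{sec:lower}. Take $h=cN^{-1/(n-1)}$, so that $|\mathcal V|\ge10N$. Let $\sigma$ be $1$ on a uniformly random row and $0$ elsewhere. Run with the same random choices on $a_*$ and on $a_\sigma$, an algorithm returns the same set with probability at least $9/10$. By Lemma \ref{lem:move}, no set is within $ch^{k-2}$ of both cut loci if $c$ is small. The two probabilities of achieving this error therefore add up to at most $11/10<4/3$. So the error $cN^{-(k-2)/(n-1)}$ cannot be achieved with probability $2/3$ for every datum.

\emph{step 4: a second lower bound.} For small $h$, set $\eps_1=h^{k-3/2}\sqrt{\log(1/h)}$. Under the law $\PP_0$, let the $\sigma_{vj}$ be independent uniform signs. For fixed $(t,v)$, the integral defining $[a_\sigma-a_*]_{a_*}$ is a sum of $O(1/h)$ independent centered terms of size $O(h^{k-1})$. Hoeffding's inequality, a union bound over the net and \eqref{eq:weak} give a constant $C_1$ such that
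\[
\PP_0\big(d_H(\Cut_b(a_\sigma),\Cut_b(a_*))\le C_1\eps_1\big)=1-o(1).
\]
Under the law $\PP_v$, the signs remain independent, but those of row $v$ have mean $\mu=C_2\sqrt{h\log(1/h)}$. Then $I_v$ has mean at least $cC_2\eps_1$ and variance $O(h^{2k-3})=o(\eps_1^2)$. If $C_2$ is a large constant, Lemma \ref{lem:move} and Chebyshev's inequality give, uniformly in $v$,
\[
\PP_v\big(d_H(\Cut_b(a_\sigma),\Cut_b(a_*))\ge4C_1\eps_1\big)=1-o(1).
\]

Suppose that an algorithm has error at most $C_1\eps_1$ with probability at least $2/3$ for every datum, and let $K$ be its output. The event $d_H(K,\Cut_b(a_*))\le2C_1\eps_1$ has probability at least $2/3-o(1)$ under $\PP_0$, and at most $1/3+o(1)$ under each $\PP_v$.

We may assume that an evaluation in a cell reveals the sign of that cell. For some row $v$, the expected number of signs revealed in that row under $\PP_0$ is at most $N/|\mathcal V|$. By the chain rule, the relative entropy of the law of the run under $\PP_0$ with respect to its law under $\PP_v$ is at most
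\[
-\tfrac12\log(1-\mu^2)\,\frac N{|\mathcal V|}\le CNh^n\log(1/h).
\]
Pinsker's inequality then forces $Nh^n\log(1/h)\ge c$. This fails for $h=c'(N\log N)^{-1/n}$ with $c'$ small and $N$ large. So the error $c(N\log N)^{-(k-3/2)/n}$ cannot be achieved either. Steps 3 and 4 together give the lower bound.
\end{proof}

\end{document}
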